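# The Kalai–Meshulam fractional Helly conjectures: a proof and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kalai and Meshulam conjectured that polynomial growth of Betti numbers forces a fractional Helly theorem. They stated one conjecture for families of sets in $\mathbb R^d$ and one for abstract simplicial complexes. We prove the first in a stronger form. It suffices to bound the Betti numbers of intersections of at most $d$ members, the sets may be arbitrary, and $\mathbb R^d$ may be replaced by any $d$-dimensional metrizable space whose $d$-th Betti number is bounded. Our bound is asymptotically optimal at small densities. We disprove the second conjecture for every degree $d\ge1$. It fails even if the polynomial is replaced by an arbitrarily slowly growing unbounded function.

## 1. Introduction

Homology is singular homology over a fixed field $\Bbbk$. We write $\tilde b_i(Y)=\dim\tilde H_i(Y)$ and $b(Y)=\sum_{i\ge0}\tilde b_i(Y)$. As usual, $\tilde b_{-1}(Y)$ is $1$ if $Y$ is empty and $0$ otherwise. Families of sets are indexed, so repetitions are allowed.

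The fractional Helly theorem of Katchalski and Liu [14] concerns $n$ convex sets in $\mathbb R^d$. If a fraction $\alpha>0$ of the $(d+1)$-tuples intersect, then some $\beta n$ of the sets share a point, where $\beta=\beta(\alpha,d)>0$. Kalai [12] and Eckhoff [7] found the optimal value $\beta=1-(1-\alpha)^{1/(d+1)}$.

In proposing a theory of "homological VC-dimension", Kalai and Meshulam [13] made two conjectures. We follow the statements in the survey of Bárány and Kalai [3, Conjectures 2.6 and 2.5].

**Conjecture G (geometric).** Let $\mathcal F$ be a family of $n$ sets in $\mathbb R^d$ such that every intersection $L$ of $m$ members has $b(L)\le\gamma m^{d+1}$. If a fraction $\alpha>0$ of the $(d+1)$-tuples intersect, then some $\beta n$ members share a point, where $\beta=\beta(\alpha,d,\gamma)>0$.

**Conjecture A (abstract).** Let $K$ be a simplicial complex on $n$ vertices whose induced subcomplexes satisfy $b(K[W])\le C|W|^d$. If $K$ has at least $\alpha\binom n{d+1}$ faces of dimension $d$, where $\alpha>0$, then $\dim K\ge\beta n$, where $\beta=\beta(\alpha,d,C)>0$.

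A version of Conjecture G, phrased with homological shatter functions, appears as [2, Conjecture 1].

### Previous results

- Alon, Kalai, Matoušek and Meshulam [1] proved the fractional Helly theorem for good covers and for $d$-Leray complexes.
- Matoušek [15] proved a fractional Helly theorem for families of bounded VC-dimension.
- Goaoc, Holmsen and Patáková [10], building on Patáková [18] and Holmsen–Lee [11], proved Conjecture G when the Betti numbers of *all* intersections are bounded by one constant.
- Bin [5] and Avvakumov, Bin and Goaoc [2] allowed this bound to diverge extremely slowly with $m$. According to [5], the permitted growth lies between the inverse Ackermann function and $\log^*m$.

The last two items are the strongest results towards Conjecture G that we know of. They rest on Ramsey-type arguments, so they give extremely small values of $\beta$. We know of no earlier proof or disproof of Conjecture A for any $d\ge1$.

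### New results

Throughout, $d\ge1$ and $X$ is a nonempty metrizable space of covering dimension at most $d$. Examples are $\mathbb R^d$, any $d$-manifold, and any finite $d$-dimensional simplicial complex. Given subsets $F_v\subseteq X$, put $F_W=\bigcap_{v\in W}F_v$ and $F_\emptyset=X$.

**Theorem 1.** Let $F_1,\dots,F_n$ be arbitrary subsets of $X$, with $n\ge d+1$. Suppose that
$$\tilde b_i(F_W)\le b\qquad\text{whenever } W\subseteq[n],\ i\ge0,\ i+|W|\le d. \tag{1}$$
Suppose that at least $\alpha\binom n{d+1}$ of the $(d+1)$-tuples intersect, where $\alpha>0$. Let $\kappa n$ be the largest number of the sets that share a point. Then
$$\alpha\le 1-(1-\kappa)^{d+1}+b\big((1+\kappa)^{d+1}-1\big). \tag{2}$$
In particular,
$$\kappa\ \ge\ \Big(1+\frac{\alpha}{b+1}\Big)^{1/(d+1)}-1\ \ge\ \frac{\alpha}{2(d+1)(b+1)}. \tag{3}$$

Taking $X=\mathbb R^d$ and $b=\gamma d^{d+1}$ shows that **Conjecture G is true**. The version in [2] follows in the same way. No growth condition is needed, because (1) says nothing about intersections of more than $d$ sets.

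For $b=0$, inequality (2) is the optimal Kalai–Eckhoff bound. For every integer $b\ge0$, the first bound in (3) is asymptotically optimal as $\alpha\to0$ (Section 3).

The results of [2, 5, 10] constrain intersections of all sizes, but only in homological degrees up to about $d/2$. Theorem 1 uses degrees up to $d-1$ for the members of the family, as the conjecture permits. So it does not formally contain those results.

Theorem 1 follows from a colourful inequality. Let $V=V_1\sqcup\dots\sqcup V_{d+1}$ be a finite set, with $n_i=|V_i|$. Call $\sigma\subseteq V$ *colourful* if it has at most one element in each $V_i$. The empty set is colourful.

**Theorem 2.** Let $(F_v)_{v\in V}$ be arbitrary subsets of $X$. Let $r_i$ be integers with $1\le r_i\le n_i$, such that each point of $X$ lies in at most $r_i$ of the sets $F_v$ with $v\in V_i$. Then
$$\prod_{i=1}^{d+1}(n_i-r_i)\ \le\ \sum_{\sigma\text{ colourful}}\Big(\prod_{i:\ \sigma\cap V_i=\emptyset}r_i\Big)\,\tilde b_{d-|\sigma|}(F_\sigma). \tag{4}$$

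The terms with $|\sigma|=d+1$ count the colourful $(d+1)$-tuples with empty intersection. For good covers in $\mathbb R^d$ all other terms vanish. In that case (4) is the optimal colourful fractional Helly bound, proved for convex sets by Bulavka, Goodarzi and Tancer [6] and for $d$-Leray complexes by McGinnis [16]. The Betti numbers in (4) are those assumed to vanish in Montejano's topological Helly theorem [17].

Our last main result concerns the abstract conjecture.

**Theorem 3.** Let $\varphi:\mathbb N\to[0,\infty)$ be nondecreasing and unbounded, let $s\ge1$, and let $\varepsilon>0$. There is a simplicial complex $K$ on $n>s$ vertices such that:

1. every set of at most $s$ vertices is a face;
2. every face has at most $\varepsilon n$ vertices;
3. $b(K[W])\le\varphi(|W|)$ for every nonempty vertex set $W$, over every field.

Taking $\varphi(m)=Cm$ and $s=d+1$ shows that **Conjecture A is false for all $d\ge1$ and $C>0$**, even when $\alpha=1$. Since $|\tilde\chi|\le b$ for nonempty complexes, the stronger Euler characteristic version stated in [3] is false too.

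### The idea behind Theorem 2

Our starting point is the method of Fløystad and Holmsen [9]. In a Stanley–Reisner ring, the size of the largest face is the Krull dimension, and a Leray condition confines the Betti table to a few linear strands. Together these facts force a linear inequality among Betti numbers, which they extract by a Boij–Söderberg decomposition. For chordal graphs of edge density $\alpha$ they recover $1-\alpha\ge(1-\kappa)^2$, which is (2) with $d=1$ and $b=0$.

Here the Stanley–Reisner ring of the nerve can have arbitrarily many strands. For example, the complements of $n$ intervals partitioning $\mathbb R$ satisfy (1) with $b=1$, and their nerve is the boundary of an $(n-1)$-simplex.

We therefore replace the ring by a complex of modules. Suppose that $X$ is triangulated and the $F_v$ are subcomplexes. In the cochain complex of $X$, attach to each simplex $\tau$ the polynomial ring $\Bbbk[x_v:\tau\subseteq F_v]$. Each of these modules has a linear resolution and Krull dimension at most $\kappa n$. The number of strands is now controlled by the dimension of $X$, whatever the topology of the intersections.

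In place of a Boij–Söderberg decomposition, we tensor with the Koszul complex of generic linear forms of each colour. Section 2 writes out the dual of one multidegree of the result, and needs no commutative algebra. Labelled cell complexes of this kind come from cellular resolutions [4]. Fløystad [8] related them to the colourful Helly theorem in the acyclic case.

## 2. Proof of Theorem 2

Extending the field does not change Betti numbers, so we assume that $\Bbbk$ is infinite. Call a family of subsets of a space, indexed by $V$, *admissible* if for every $i$ each point lies in at most $r_i$ of the sets indexed by $V_i$.

### 2.1. An auxiliary complex

Let $E_i=\Bbbk^{r_i}$. Choose vectors $a_v\in E_i$ for $v\in V_i$ such that any $r_i$ of them are linearly independent. For example, take $a_v=(1,t_v,\dots,t_v^{r_i-1})$ with distinct $t_v\in\Bbbk$.

Regard the map $\Bbbk^{V_i}\to E_i$, $e_v\mapsto a_v$, as a chain complex in degrees $1$ and $0$. Put
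$$(P,\delta)=\bigotimes_{i=1}^{d+1}\big(\Bbbk^{V_i}\to E_i\big).$$

For colourful $\sigma$, let $P_\sigma\subseteq P$ be the tensor product whose $i$-th factor is $\Bbbk e_v$ if $\sigma\cap V_i=\{v\}$, and is $E_i$ if $\sigma\cap V_i=\emptyset$. Then $P=\bigoplus_\sigma P_\sigma$, the summand $P_\sigma$ lies in degree $|\sigma|$, and
$$\dim P_\sigma=\prod_{i:\ \sigma\cap V_i=\emptyset}r_i,\qquad \delta P_\sigma\subseteq\bigoplus_{v\in\sigma}P_{\sigma\setminus\{v\}}. \tag{5}$$

For $L\subseteq V$, consider the subcomplex
$$P(L)=\bigoplus_{\sigma\subseteq L}P_\sigma=\bigotimes_{i=1}^{d+1}\big(\Bbbk^{L\cap V_i}\to E_i\big).$$
The Künneth formula gives two facts.

**(P1)** If $|L\cap V_i|\le r_i$ for all $i$, then $P(L)$ has homology only in degree $0$. Indeed, each map $\Bbbk^{L\cap V_i}\to E_i$ is injective.

**(P2)** The space $Z=H_{d+1}(P)$ of top-degree cycles has dimension $\prod_i(n_i-r_i)$. Indeed, it is the tensor product of the kernels of the surjections $\Bbbk^{V_i}\to E_i$.

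### 2.2. The complex of a family

Let $\tilde C(Y)$ be the augmented singular chain complex of a space $Y$. Its part in degree $-1$ is $\Bbbk\cdot\mathbf 1$, also when $Y$ is empty. Define
$$T(X,F)=\bigoplus_{\sigma\text{ colourful}}P_\sigma\otimes\tilde C(F_\sigma)\ \subseteq\ P\otimes\tilde C(X).$$
We use the total grading and the usual differential
$$D(p\otimes c)=\delta p\otimes c+(-1)^{|\sigma|}p\otimes\partial c\qquad(p\in P_\sigma).$$
By (5) and the inclusions $F_\sigma\subseteq F_{\sigma\setminus\{v\}}$, the subspace $T(X,F)$ is a subcomplex.

The construction is functorial. A continuous map $f:X\to Y$ with $f(F_v)\subseteq G_v$ for all $v$ induces a chain map $T(X,F)\to T(Y,G)$. This chain map is the identity on $P\otimes\mathbf 1$.

**Lemma 4.** The dimension of $H_d(T(X,F))$ is at most the right-hand side of (4).

*Proof.* The summands with $|\sigma|\le k$ form a subcomplex, so we obtain a finite filtration. Its $k$-th quotient is
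$$\bigoplus_{|\sigma|=k}P_\sigma\otimes\tilde C(F_\sigma),$$
with differential $(-1)^k\,\mathrm{id}\otimes\partial$. The homology of this quotient in total degree $d$ is $\bigoplus_{|\sigma|=k}P_\sigma\otimes\tilde H_{d-k}(F_\sigma)$.

By the long exact homology sequences, $\dim H_d(T(X,F))$ is at most the sum over $k$ of the dimensions of these spaces. Now use (5). ∎

For $z\in Z$, the element $z\otimes\mathbf 1$ is a cycle of $T(X,F)$ of degree $(d+1)-1=d$. By (P2) and Lemma 4, Theorem 2 follows from the next statement.

**Proposition 5.** If $F$ is admissible, then the map $Z\to H_d(T(X,F))$ given by $z\mapsto[z\otimes\mathbf 1]$ is injective.

We prove this first for subcomplexes and then for arbitrary sets.

### 2.3. The simplicial case

Let $Y$ be a finite simplicial complex of dimension at most $d$. Let $(G_v)_{v\in V}$ be an admissible family of subcomplexes. Define $T^\Delta$ in the same way as $T(Y,G)$, using augmented simplicial chains.

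An ordering of the vertices of $Y$ gives an inclusion $T^\Delta\to T(Y,G)$. Simplicial and singular homology agree, so this inclusion induces isomorphisms on the homology of the filtration quotients from Lemma 4. By the five lemma it induces an isomorphism on homology. We may therefore work with $T^\Delta$.

For a nonempty simplex $\tau$ of $Y$, put $L_\tau=\{v:\tau\in G_v\}$. Then $\tau\in G_\sigma$ if and only if $\sigma\subseteq L_\tau$. Grouping terms by simplices gives a decomposition of vector spaces
$$T^\Delta=(P\otimes\mathbf 1)\ \oplus\ \bigoplus_{\emptyset\ne\tau\in Y}P(L_\tau)\otimes\tau .$$
The first summand is a subcomplex, and $H_d(P\otimes\mathbf 1)=Z\otimes\mathbf 1$.

Let $Q=T^\Delta/(P\otimes\mathbf 1)$, and filter $Q$ by $\dim\tau$. The filtration quotients are direct sums of the complexes $P(L_\tau)\otimes\tau$, with differential $\delta\otimes\mathrm{id}$. Admissibility gives $|L_\tau\cap V_i|\le r_i$ for all $i$. By (P1), the complex $P(L_\tau)\otimes\tau$ has homology only in total degree $\dim\tau$, which is at most $d$.

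Hence $H_{d+1}(Q)=0$. The exact sequence
$$0=H_{d+1}(Q)\longrightarrow H_d(P\otimes\mathbf 1)\longrightarrow H_d(T^\Delta)$$
proves Proposition 5 for $(Y,G)$.

### 2.4. Arbitrary sets

**Lemma 6.** Let $A$ be a nonempty compact metrizable space of covering dimension at most $d$. Let $(A_v)_{v\in V}$ be an admissible family of closed subsets. Then there are a finite simplicial complex $Y$ of dimension at most $d$, an admissible family $(G_v)_{v\in V}$ of subcomplexes, and a continuous map $f:A\to Y$ with $f(A_v)\subseteq G_v$ for all $v$.

*Proof.* For $x\in A$, the set
$$O_x=A\setminus\bigcup_{v:\ x\notin A_v}A_v$$
is an open neighbourhood of $x$. By compactness and the definition of covering dimension, the cover $\{O_x\}$ has a finite open refinement $\mathcal U$ in which each point lies in at most $d+1$ members.

Let $Y$ be the nerve of $\mathcal U$, so that $\dim Y\le d$. Let $G_v$ consist of the simplices $\{U_0,\dots,U_q\}$ with $U_0\cap\dots\cap U_q\cap A_v\ne\emptyset$.

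A partition of unity subordinate to $\mathcal U$ defines a continuous map $f:A\to Y$. It sends each point $x$ into the simplex $\{U\in\mathcal U:x\in U\}$. Therefore $f(A_v)\subseteq G_v$.

Suppose that the subcomplexes $G_v$, $v\in W$, share a point. Then they share a vertex $U$, and $U\subseteq O_x$ for some $x$. For each $v\in W$, the set $A_v$ meets $U$ and hence meets $O_x$. By the definition of $O_x$, this forces $x\in A_v$. So the sets $A_v$, $v\in W$, share a point. It follows that $(G_v)$ is admissible. ∎

*Proof of Proposition 5.* Suppose that $z\in Z$ and $z\otimes\mathbf 1=Dw$ with $w\in T(X,F)$. Only finitely many singular simplices occur in $w$.

Let $A$ be the union of their images and one further point of $X$. Let $A_v$ be the union of those images that are contained in $F_v$. The set $A$ is compact, hence closed in $X$, so it has covering dimension at most $d$. The sets $A_v$ are compact, and they form an admissible family because $A_v\subseteq F_v$.

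A singular simplex occurring in the $\sigma$-component of $w$ has its image in $F_v$ for every $v\in\sigma$. Its image therefore lies in $A_v$ for every $v\in\sigma$. Thus $w\in T(A,(A_v))$, and $z\otimes\mathbf 1$ is a boundary in that complex.

Apply the chain map induced by the map $f$ of Lemma 6. It fixes $z\otimes\mathbf 1$, so this cycle is a boundary in $T(Y,G)$. By Section 2.3, $z=0$. ∎

This completes the proof of Theorem 2.

## 3. The fractional Helly theorem

*Proof of Theorem 1.* Apply Theorem 2 with each colour class a copy of $F_1,\dots,F_n$. Then $n_i=n$ and $r_i=\kappa n\ge1$.

Choose $d+1$ indices from $[n]$ independently and uniformly. Extend the resulting set, uniformly at random, to a set of exactly $d+1$ indices. By symmetry the extended set is uniformly distributed, so its members intersect with probability at least $\alpha$. The originally chosen sets therefore also intersect with probability at least $\alpha$. Hence the terms of (4) with $|\sigma|=d+1$ sum to at most $(1-\alpha)n^{d+1}$.

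Now let $0\le k\le d$. There are $\binom{d+1}k n^k$ colourful sets $\sigma$ of size $k$. For each of them $F_\sigma=F_W$ for some $W\subseteq[n]$ with $|W|\le k$, so (1) gives $\tilde b_{d-k}(F_\sigma)\le b$. Dividing (4) by $n^{d+1}$ yields
$$(1-\kappa)^{d+1}\le 1-\alpha+b\sum_{k=0}^d\binom{d+1}k\kappa^{d+1-k}.$$
The sum equals $(1+\kappa)^{d+1}-1$, which proves (2).

Bernoulli's inequality gives
$$1-(1-\kappa)^{d+1}\le(d+1)\kappa\le(1+\kappa)^{d+1}-1.$$
So (2) implies $\alpha\le(b+1)\big((1+\kappa)^{d+1}-1\big)$, which is the first inequality in (3). For the second, note that for $0\le x\le1$,
$$(1+x)^{1/(d+1)}-1\ge\frac{\ln(1+x)}{d+1}\ge\frac{x}{2(d+1)}.\qquad∎$$

### Sharpness

Fix an integer $b\ge0$ and $\alpha\in(0,1)$. We combine $b+1$ copies of the standard extremal example for convex sets.

Take disjoint open balls $B_0,\dots,B_b$ in $\mathbb R^d$, and disjoint sets $S_0,\dots,S_b\subseteq[n]$ of size $s$. For each $j$, choose hyperplanes $H_{1j},\dots,H_{nj}$ such that any $d$ of them meet inside $B_j$ and no $d+1$ of them share a point. Define $F_v\subseteq\bigcup_jB_j$ by
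$$F_v\cap B_j=\begin{cases}B_j&\text{if }v\in S_j,\\ H_{vj}\cap B_j&\text{otherwise.}\end{cases}$$

Every intersection of members has at most $b+1$ components, each of them convex, so (1) holds. No point lies in more than $s+d$ sets. Every $(d+1)$-tuple with an index in some $S_j$ intersects. The fraction of intersecting tuples is therefore at least $1-(1-(b+1)s/n)^{d+1}$.

Let $\beta^*$ be the best lower bound on $\kappa$ valid for all $n$ under the hypotheses of Theorem 1 in $\mathbb R^d$. Letting $n\to\infty$ in the example gives
$$\Big(1+\frac\alpha{b+1}\Big)^{1/(d+1)}-1\ \le\ \beta^*\ \le\ \frac{1-(1-\alpha)^{1/(d+1)}}{b+1}.$$
Consequently,
$$\beta^*=(1+O(\alpha))\,\frac{\alpha}{(d+1)(b+1)}\qquad\text{as }\alpha\to0.$$

### A $(p,q)$-theorem on arbitrary manifolds

For $W=\emptyset$, the proof of Theorem 1 used only the condition $\tilde b_d(X)\le b$. The lower Betti numbers of $X$ play no role. This gives the following.

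**Corollary 7.** For all $p\ge q\ge d+1$ and $b\ge0$ there is $N=N(p,d,b)$ with the following property. Suppose $\tilde b_d(X)\le b$. Let $\mathcal F$ be a finite family of nonempty subsets of $X$ with $\tilde b_i(\bigcap\mathcal G)\le b$ for all $0\le i<d$ and all nonempty $\mathcal G\subseteq\mathcal F$. If among any $p$ members some $q$ intersect, then some set of at most $N$ points meets every member.

*Proof.* Let $\mathcal F^\cap$ be the family of intersections of nonempty subfamilies of $\mathcal F$. By the observation above, the bound (3) holds for every finite list of members of $\mathcal F^\cap$.

Alon, Kalai, Matoušek and Meshulam [1, Theorems 8(i) and 9] proved the following. If $\mathcal F^\cap$ satisfies a fractional Helly theorem for $(d+1)$-tuples with a function $\beta(\alpha)>0$, and $\mathcal F$ has the $(p,d+1)$-property, then the piercing number of $\mathcal F$ is bounded in terms of $p$, $d$ and $\beta(\cdot)$. The $(p,q)$-property implies the $(p,d+1)$-property, so the corollary follows. ∎

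A connected $d$-manifold has $\tilde b_d\le1$. The corollary therefore applies to every connected $d$-manifold, with a bound that does not depend on the manifold.

## 4. Proof of Theorem 3

We use complexes in which all small sets are faces, every face misses a quarter of the vertices, and every induced subcomplex is a simplex or a homotopy sphere. We compose these at widely separated scales. Each composition reduces the relative size of the largest face. It creates new homology only on vertex sets so large that $\varphi$ already exceeds the resulting Betti numbers.

### 4.1. The building block

The block comes from Gale's classical configuration of points on the moment curve with alternating signs. Fix $t\ge1$ and identify $\mathbb R^t$ with the real polynomials of degree less than $t$. Let $M_t$ be the nerve of the open halfspaces
$$H_i=\{p\in\mathbb R^t:(-1)^ip(i)>0\},\qquad i\in[4t].$$

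**Lemma 8.**

(a) Every set of at most $t$ vertices is a face of $M_t$.

(b) Every face of $M_t$ has at most $3t$ vertices.

(c) For nonempty $W\subseteq[4t]$, the complex $M_t[W]$ is a simplex or is homotopy equivalent to $S^{t-1}$.

*Proof.* List a set $\sigma\subseteq[4t]$ in increasing order, and let $c(\sigma)$ be the number of consecutive pairs in the list that have different parity. We claim that $\sigma$ is a face if and only if $c(\sigma)\le t-1$.

A polynomial in $\bigcap_{i\in\sigma}H_i$ has a root between the two elements of each such pair. This gives one direction. Conversely, take a polynomial of degree $c(\sigma)$ with one simple root between the two elements of each such pair. It or its negative has the required signs. This proves the claim, and (a) follows.

For (b), suppose that a face $\sigma$ contains exactly $j$ of the $2t$ pairs $\{2i-1,2i\}$. Then $j\le c(\sigma)\le t-1$, so $|\sigma|\le2t+j<3t$.

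For (c), suppose that $W$ is not a face. Then $W$ contains elements $i_0<\dots<i_t$ of alternating parity. Every polynomial $p$ of degree less than $t$ has vanishing $t$-th divided difference:
$$\sum_{j=0}^t\frac{p(i_j)}{\prod_{l\ne j}(i_j-i_l)}=0.$$
The denominators alternate in sign. So there are $\lambda_j>0$ with $\sum_j\lambda_j(-1)^{i_j}p(i_j)=0$ for all $p\in\mathbb R^t$.

If $p$ lies in none of the $H_{i_j}$, then every term of this sum is nonpositive, and hence zero. Then $p$ has $t+1$ roots, so $p=0$. Therefore $\bigcup_{i\in W}H_i=\mathbb R^t\setminus\{0\}$. The nerve theorem for open convex sets gives $M_t[W]\simeq S^{t-1}$. ∎

### 4.2. Composition

Let $K$ be a complex with vertex set $U$, and let $\pi:U\times[4t]\to U$ be the projection. For $\sigma\subseteq U\times[4t]$ and $u\in U$, write $\sigma_u=\{i:(u,i)\in\sigma\}$. Define the lexicographic product
$$K\circ M_t=\{\sigma\subseteq U\times[4t]:\ \pi(\sigma)\in K\text{ and }\sigma_u\in M_t\text{ for all }u\in U\}.$$
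This is a simplicial complex.

**Lemma 9.** Let $K'=K\circ M_t$, and let $W\subseteq U\times[4t]$ be nonempty.

(a) If $|W|\le t$, then $K'[W]\simeq K[\pi(W)]$.

(b) In all cases, $b(K'[W])\le3^{|U|}$.

*Proof.* (a) By Lemma 8(a), a set $\sigma\subseteq W$ is a face of $K'$ if and only if $\pi(\sigma)\in K$. Choose a map $\iota:\pi(W)\to W$ with $\pi\iota=\mathrm{id}$. Both $\pi$ and $\iota$ are simplicial maps. For every face $\sigma$ of $K'[W]$, the set $\sigma\cup\iota\pi(\sigma)$ is also a face. Hence $\iota\pi$ is homotopic to the identity by a straight-line homotopy.

(b) Filter the augmented simplicial chain complex of $K'[W]$ by $|\pi(\sigma)|$. The associated graded complex is a direct sum over the faces $\tau$ of $K[\pi(W)]$, including $\tau=\emptyset$.

The summand for $\tau$ has as a basis the faces $\sigma$ with $\pi(\sigma)=\tau$. Such a face is a choice of a nonempty face of $M_t[W_u]$ for each $u\in\tau$. The differential keeps exactly those vertex deletions that leave all the chosen faces nonempty. So, up to a shift of degree, this summand is isomorphic to the tensor product over $u\in\tau$ of the unaugmented chain complexes of $M_t[W_u]$.

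By Lemma 8(c), each factor has homology of total dimension at most $2$. By the Künneth formula, the summand has homology of total dimension at most $2^{|\tau|}$. Hence
$$b(K'[W])\le\sum_{\tau\subseteq U}2^{|\tau|}=3^{|U|}.\qquad∎$$

### 4.3. Iteration

Let $K_0$ be a single vertex. Suppose that $K_j$ has been defined and has $n_j$ vertices. Since $\varphi$ is nondecreasing and unbounded, we can choose an integer $t_j\ge s$ with $\varphi(t_j)\ge3^{n_j}$. Put
$$K_{j+1}=K_j\circ M_{t_j},\qquad n_{j+1}=4t_jn_j.$$
We prove three properties by induction on $j$. All three are clear for $K_0$.

*Every set of at most $s$ vertices is a face.* Take such a set in $K_{j+1}$. Its projection is a face of $K_j$ by induction, and its fibres are faces of $M_{t_j}$ by Lemma 8(a).

*Every face of $K_j$ has at most $(3/4)^jn_j$ vertices.* A face of $K_{j+1}$ has at most $(3/4)^jn_j$ nonempty fibres. Each fibre has at most $3t_j$ elements by Lemma 8(b). The product of these two bounds is $(3/4)^{j+1}n_{j+1}$.

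*For every nonempty $W$, we have $b(K_j[W])\le\varphi(|W|)$.* Let $W$ be a nonempty vertex set of $K_{j+1}$. If $|W|\le t_j$, then Lemma 9(a) and induction give
$$b(K_{j+1}[W])=b(K_j[\pi(W)])\le\varphi(|\pi(W)|)\le\varphi(|W|).$$
If $|W|>t_j$, then Lemma 9(b) gives
$$b(K_{j+1}[W])\le3^{n_j}\le\varphi(t_j)\le\varphi(|W|).$$

Finally, choose $j\ge1$ with $(3/4)^j\le\varepsilon$, and take $K=K_j$. It has at least $4s$ vertices. The construction does not depend on the field, so Theorem 3 follows. ∎

## 5. Remaining questions

Our counterexamples are not flag complexes, and the construction needs $\varphi$ to be unbounded. We therefore do not decide Conjecture A restricted to flag complexes. Nor do we decide the case $d=0$ for general complexes; for flag complexes that case is known (see [3, §2.5]). It would also be interesting to know whether a $(p,q)$-theorem holds under hypothesis (1) alone.
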